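\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Map}{\mathit{Map}}
\newcommand{\Dehn}{\mathit{Dehn}}
\newcommand{\Stein}{\mathit{Stein}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}

\title{Positivity of monodromy is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on any fixed surface with boundary and sufficiently large genus, no algorithm decides whether a mapping class is a product of positive Dehn twists. This remains true for monodromies of open books that are known to support Stein fillable contact structures. As a corollary, it is undecidable whether a given list of vanishing cycles can be completed to that of a Lefschetz pencil. The main tool is a construction that forces a positive factorization to split into two parts, which are prescribed outside a chosen subsurface.
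\end{abstract}

\maketitle

\section{Introduction}

A contact $3$--manifold is Stein fillable if and only if the monodromy of some supporting open book is a product of right handed Dehn twists \cite{AO,Giroux,LP}. Such a product describes a Lefschetz fibration over the disk, and when it equals the boundary twist it describes a Lefschetz pencil on a closed $4$--manifold. It is therefore a basic problem to recognize the mapping classes that admit such a factorization; see \cite{Auroux,HKM,Wand}. In this paper we show that the problem has no algorithmic solution.

\subsection{Positive monodromy and Stein fillings}
Let $\Sigma$ be a compact oriented surface with non-empty boundary, and let $\Map(\Sigma)$ be its mapping class group relative to the boundary. The right handed Dehn twists generate a monoid $\Dehn^+(\Sigma)$, whose elements we call \emph{positive}. Baker, Etnyre and Van Horn-Morris \cite{BEV} and Baldwin \cite{Baldwin} proved that the monodromies supporting Stein fillable contact structures also form a monoid, denoted $\Stein(\Sigma)$.

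The two monoids agree for planar surfaces by a theorem of Wendl \cite{Wendl}. They differ in genus two \cite{BEV,Wand}, and Brejevs and Wand showed that they differ for every non-planar surface \cite{BW}. The arguments in \cite{BEV,BW} rely on special features of low genus. The first uses the abelianization of the genus two mapping class group. The second uses Orevkov's solution of the quasipositivity problem for $3$--braids \cite{Orevkov}, which decides positivity on the one-holed torus.

Several related properties are decidable in every genus. These include being right veering \cite{OR} and having non-zero Heegaard Floer contact invariant \cite{Plam}. Recently Kegel and Ren showed that strong quasipositivity of links is decidable as well \cite{KR}. Positivity behaves differently.

\begin{thm}\label{thm:main}
There is an integer $g_0$ with the following property. If $\Sigma$ has non-empty boundary and genus at least $g_0$, then no algorithm decides whether a word in a fixed finite generating set of $\Map(\Sigma)$ represents an element of $\Dehn^+(\Sigma)$. There is no such algorithm even for inputs that are guaranteed to lie in $\Stein(\Sigma)$.
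\end{thm}

This follows from the Novikov--Boone theorem, which provides a finitely presented group with unsolvable word problem (see \cite{LS}), and from the next result.

\begin{thm}\label{thm:encode}
Let $G$ be a finitely presented group and $S$ a finite generating set closed under inversion. There are a surface $\Sigma$ with connected boundary and elements $\phi$ and $\psi_s$, $s\in S$, of $\Map(\Sigma)$ such that for every non-empty word $w=s_1\cdots s_n$ the mapping class
\[
\phi_w=\psi_{s_1}\cdots\psi_{s_n}\phi
\]
\begin{enumerate}
\item lies in $\Stein(\Sigma)$, and
\item lies in $\Dehn^+(\Sigma)$ if and only if $w=1$ in $G$.
\end{enumerate}
\end{thm}

\begin{rem}
It is well known that mapping class groups of large genus have finitely generated subgroups with unsolvable membership problem, since they contain a product of two non-abelian free groups. This says nothing about $\Dehn^+(\Sigma)$, which is invariant under conjugation and generates the whole group.

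Our results do not settle whether Stein fillability itself is decidable. The constant $g_0$ depends on the size of a presentation with unsolvable word problem, and we have not tried to make it small.
\end{rem}

\subsection{Obstructions and Lefschetz pencils}
The positive elements can be listed by a machine. So Theorem~\ref{thm:encode} shows that no computable system of obstructions accounts for the difference between $\Dehn^+(\Sigma)$ and $\Stein(\Sigma)$.

\begin{cor}\label{cor:obstruct}
Let $\Sigma$ be as in Theorem~\ref{thm:main}. Suppose an algorithm takes elements of $\Map(\Sigma)$ as input and halts only on non-positive ones. Then it fails to halt on infinitely many non-positive elements of $\Stein(\Sigma)$.
\end{cor}

If $\partial\Sigma$ is connected, a positive factorization of the boundary twist $\Delta_\Sigma$ is the monodromy of a Lefschetz pencil with one base point. We write $D_c$ for the right handed twist about $c$.

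\begin{cor}\label{cor:pencil}
Let $\Sigma$ have connected boundary and sufficiently large genus. No algorithm decides, given curves $c_1,\dots,c_k$ on $\Sigma$, whether there are further curves $c_{k+1},\dots,c_n$ with $D_{c_1}\cdots D_{c_n}=\Delta_\Sigma$.
\end{cor}

\subsection{Splitting positive factorizations}
A positive factorization of a product $\theta_2\theta_1$ usually tells us nothing about the two factors. The next theorem changes this, at the cost of enlarging the surface slightly and conjugating one factor. For a subsurface $F\subset\Sigma$ we regard elements of $\Map(F)$ as elements of $\Map(\Sigma)$ by extending them by the identity.

\begin{thm}\label{thm:split}
Let $\Sigma$ have connected boundary and at most one marked point. Let $F$ be a compact connected subsurface of the interior of $\Sigma$ that is not a disk, contains the marked point if there is one, and has connected complement. Let $\Sigma^+$ be the boundary sum of $\Sigma$ with two annuli. Then there is an element $K\in\Map(\Sigma^+)$, commuting with $\Map(F)$, such that for all $\theta_1,\theta_2\in\Map(\Sigma)$ the following are equivalent:
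\begin{enumerate}
\item $\theta_2K\theta_1K^{-1}$ is positive in $\Map(\Sigma^+)$;
\item there is $\beta\in\Map(F)$ such that $\theta_2\beta$ and $\beta^{-1}\theta_1$ are positive in $\Map(\Sigma)$.
\end{enumerate}
\end{thm}

After some preliminaries in Section~\ref{sec:order}, we prove Theorem~\ref{thm:split} in Section~\ref{sec:split}. In Section~\ref{sec:encode} we choose $F$, $\theta_1$ and $\theta_2$ so that any $\beta$ as in (2) must be a push of the marked point. A derivation of $w=1$ from the relations of $G$ will give a loop to push along, and we will see that no loop works if $w\neq1$. In Section~\ref{sec:apps} we use Theorem~\ref{thm:split} again, first to remove the marked point and then, together with the main results of \cite{BEV}, to make the examples Stein fillable.

\section{The order defined by positive Dehn twists}\label{sec:order}

Surfaces are compact and oriented and have non-empty boundary. They may have marked points, each of which is fixed by all diffeomorphisms and isotopies. Mapping classes are composed from right to left and paths from left to right.

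Write $\phi\geq\psi$ if $\phi\psi^{-1}$ is positive. Since conjugates of positive elements are positive, this relation is preserved by multiplication on either side, and inequalities can be multiplied. It is also preserved by forgetting a marked point.

\subsection{Arcs}
Consider properly embedded arcs that miss the marked points and start at a given point of $\partial\Sigma$, up to isotopy fixing their endpoints. They are totally ordered: $b>a$ if $b$ leaves the starting point to the right of $a$ when the two are in minimal position. Equivalently, one compares the endpoints of their lifts to the universal cover. The group $\Map(\Sigma)$ preserves this order. Moreover $D_c(a)\geq a$, with equality only if $c$ can be isotoped off $a$; see \cite{HKM}. (Marked points can be replaced by boundary components here.) Thus
\begin{equation}\label{eq:veer}
\phi\geq\psi\quad\text{implies}\quad\phi(a)\geq\psi(a)\ \text{ for every arc } a.
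\end{equation}
The following consequence is well known; compare \cite[Section 2.1]{BMV}.

\begin{lem}\label{lem:cut}
If $D_{c_1}\cdots D_{c_n}$ fixes each of a collection of disjoint arcs, then every $c_i$ can be isotoped off their union. In particular, if $\Sigma'$ is obtained from $\Sigma$ by attaching $1$--handles, then an element of $\Map(\Sigma)$ is positive if and only if it is positive in $\Map(\Sigma')$.
\end{lem}

\begin{proof}
For each arc $a$ of the collection we have $a\leq D_{c_n}(a)\leq D_{c_{n-1}}D_{c_n}(a)\leq\dots\leq a$, so every twist fixes $a$. Hence $c_i$ misses all the arcs once it is in minimal position with them. For the second statement use the cocores of the handles, and recall that $\Map(\Sigma)\to\Map(\Sigma')$ is injective.
\end{proof}

\subsection{Powers of the boundary twist}
The commutator trick in the next proof comes from the constructions of arbitrarily long positive factorizations in \cite{BKM,BV,DKP,BMV}. For the generators and relations that we use, see \cite{FM}.

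\begin{lem}\label{lem:dom}
Let $\Sigma$ have connected boundary, genus at least two and at most one marked point, and put $\Delta=\Delta_\Sigma$.
\begin{enumerate}
\item For each $\psi\in\Map(\Sigma)$ there is $N\geq 0$ with $\psi\leq\Delta^N$.
\item There is $N$ such that $D_c^n\leq\Delta^N$ for all non-separating $c$ and all $n\in\Z$.
\item Let $A\subset\Sigma$ be a subsurface with connected boundary whose genus is at least two and less than that of $\Sigma$. It may contain the marked point. There is $N$ such that $\psi\leq\Delta^N$ for all $\psi\in\Map(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
By the chain relation, $\Delta$ is a non-empty product of right handed twists about non-separating curves. Since $\Delta$ is central, $D_c^{-1}\leq D_c\leq\Delta$ for every non-separating $c$. These twists generate $\Map(\Sigma)$, which proves (1).

For (2), choose a chain $a,b,a'$ in a genus two subsurface, and let $d,e$ be the boundary curves of its neighborhood. We choose it so that $d\cup a'$ and $a\cup e$ both have connected complement. The relation $D_dD_e=(D_aD_bD_{a'})^4$ gives $D_dD_e\geq D_a^2D_{a'}$. So $M=D_dD_eD_a^{-1}D_{a'}^{-1}$ satisfies $M\geq D_a$. Choose $f$ with $f(d)=a$ and $f(a')=e$, and put $u=D_dD_{a'}^{-1}$. By (1) there is $k$ with $f^{\pm1}\leq\Delta^k$. For $n\geq0$,
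\[
D_a^{-n}\leq D_a^n\leq M^n=(u^nfu^{-n})f^{-1}\leq\Delta^{2k}.
\]
Conjugating gives (2).

For (3), choose a pair of pants on each side of $\partial A$, bounded by $\partial A$ and two curves that are non-separating in $\Sigma$. The lantern relation on their union gives $\Delta_A\leq D_{c_1}D_{c_2}D_{c_3}D_{c_4}$, where the $c_i$ are disjoint and non-separating. By (2), all powers of $\Delta_A$ are then bounded above by a single power of $\Delta$. Now apply (1) to $A$.
\end{proof}

\subsection{Pushing a marked point}
For a loop $z$ based at a marked point $y$, let $P(z)$ be the mapping class that pushes $y$ along $z^{-1}$. With this convention $P$ is a homomorphism, and $\phi P(z)\phi^{-1}=P(\phi(z))$. By the Birman exact sequence, $P$ identifies the fundamental group of the complement of the other marked points with the kernel of the map that forgets $y$.

A \emph{lasso} is a loop $\mu=\gamma\lambda\gamma^{-1}$, where $\lambda$ is an oriented simple closed curve and $\gamma$ is a path from $y$ to $\lambda$ that misses a parallel copy $c$ of $\lambda$ lying on its right. We call $c$ the \emph{twisting curve} of the lasso.

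\begin{lem}\label{lem:lasso}
Suppose $z'=\mu_1\cdots\mu_nz$, where the $\mu_j$ are lassos with twisting curves $c_j$. Suppose also that one of $z,z'$ is represented by a loop missing all the $c_j$. Then $P(z')\,\psi\,P(z)^{-1}$ is positive for $\psi=D_{c_n}\cdots D_{c_1}$.
\end{lem}

\begin{proof}
Pushing a point along $\lambda$ is the product of a right handed twist about the parallel copy on its right and a left handed twist about the one on its left. Sliding $y$ along $\gamma$ does not move $c$. Therefore $P(\mu_j)=D_{c_j'}D_{c_j}^{-1}\geq D_{c_j}^{-1}$ for some curve $c_j'$. Multiplying these inequalities gives $P(z')P(z)^{-1}\geq\psi^{-1}$. Finally, $\psi$ commutes with $P(z)$ or with $P(z')$.
\end{proof}

\section{The proof of Theorem~\ref{thm:split}}\label{sec:split}

Fix a base point $*\in\partial\Sigma$ and let $Q$ be the closure of $\Sigma\setminus F$. Choose simple loops $g_1,\dots,g_m$ at $*$, otherwise disjoint, that form a spine of $Q$. A mapping class that fixes the based homotopy class of each $g_i$, in the complement of the marked point, can be isotoped to fix this spine and hence $Q$. So it belongs to $\Map(F)$.

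Let $\widehat\Sigma$ be the boundary sum of $\Sigma$, near $*$, with an annulus and with a disk containing a new marked point $p$. We obtain $\Sigma^+$ by replacing $p$ with a boundary component. Regard the $g_i$ as loops based at $p$, and let $f$ be the loop at $p$ that goes around the annulus. Set
\begin{gather*}
(h_1,\dots,h_{2m})=(g_1^{-1},\dots,g_m^{-1},g_1,\dots,g_m),\\
k=f\,h_1\,f\,h_2\cdots f\,h_{2m}\,f .
\end{gather*}
In this section $P$ denotes pushing $p$. Let $K\in\Map(\Sigma^+)$ be a lift of $P(k)$ supported away from $F$. It commutes with $\Map(F)$, so for $\beta\in\Map(F)$ we have
\[
\theta_2K\theta_1K^{-1}=(\theta_2\beta)\,K(\beta^{-1}\theta_1)K^{-1}.
\]
Thus (2) implies (1).

Now assume (1). Then $\Theta=\theta_2P(k)\theta_1P(k)^{-1}$ is a product of right handed twists in $\Map(\widehat\Sigma)$. We first cut this factorization into pieces and then compare the pieces using arcs.

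\smallskip
\noindent{\bf Step I} --- {\em There are $\beta_0,\dots,\beta_{2m}\in\Map(\Sigma)$ such that, in $\Map(\widehat\Sigma)$,}
\begin{equation}\label{eq:pieces}
\theta_2\beta_0\geq1,\qquad
P(h_j)\beta_jP(h_j)^{-1}\geq\beta_{j-1}\quad(1\leq j\leq 2m),\qquad
\beta_{2m}^{-1}\theta_1\geq1 .
\end{equation}

Let $\pi$ be the fundamental group of $\Sigma$ minus its marked point. The subgroup of $\Map(\widehat\Sigma)$ generated by $\Map(\Sigma)$ and the pushes of $p$ is
\[
H=(\pi*\langle f\rangle)\rtimes\Map(\Sigma).
\]
Since $\Map(\Sigma)$ fixes $f$, this is the HNN extension of $H_0=\pi\rtimes\Map(\Sigma)$ whose stable letter $t=P(f)$ centralizes $\Map(\Sigma)$.

Forgetting $p$ takes $\Theta$ to $\theta_2\theta_1\in\Map(\Sigma)$. By Lemma~\ref{lem:cut}, each curve of the factorization can be isotoped into $\Sigma$ after $p$ is forgotten. So each of the twists is conjugate, by a push of $p$, to a right handed twist in $\Map(\Sigma)\subset H_0$.

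We now use the standard band argument for HNN extensions. Realize $H$ as the fundamental group of a space $Y=Y_0\cup(Y_1\times[0,1])$, where $\pi_1(Y_0)=H_0$, $\pi_1(Y_1)=\Map(\Sigma)$, and $t$ runs once along the interval. The factorization gives a map to $Y$ from a disk with one hole for each twist. The boundary of each hole maps to a loop in $Y_0$ representing a right handed twist, and the outer boundary reads
\[
\theta_2\;t\,P(h_1)\,t\cdots P(h_{2m})\,t\;\theta_1\;t^{-1}P(h_{2m})^{-1}\cdots t^{-1}P(h_1)^{-1}t^{-1}.
\]
Make the map transverse to $Y_1\times\{1/2\}$. The preimage of this subspace consists of circles, which we ignore, and disjoint arcs, each joining a letter $t$ to a letter $t^{-1}$. All the letters $t$ precede all the letters $t^{-1}$, so these $2m+1$ arcs are nested. They represent elements $\beta_0,\dots,\beta_{2m}$ of $\pi_1(Y_1)$, listed from the outermost to the innermost.

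The arcs cut the disk into regions whose outer boundaries read
\[
\theta_2\beta_0,\qquad P(h_j)\beta_jP(h_j)^{-1}\beta_{j-1}^{-1},\qquad \theta_1\beta_{2m}^{-1}.
\]
Each of these is a product of conjugates of the twists belonging to the holes in its region. This proves \eqref{eq:pieces}.

\smallskip
\noindent{\bf Step II} --- {\em The element $\beta=\beta_m$ satisfies (2).}

Forget $p$ in \eqref{eq:pieces} and apply Lemma~\ref{lem:cut}. We find that in $\Map(\Sigma)$
\[
\theta_2^{-1}\leq\beta_0\leq\beta_1\leq\dots\leq\beta_{2m}\leq\theta_1 .
\]
In particular $\theta_2\beta$ and $\beta^{-1}\theta_1$ are positive.

Let $a$ be the arc that cuts off the disk containing $p$. It is fixed by $\Map(\Sigma)$. Put $a_i=P(g_i)(a)$. Apply the middle inequality of \eqref{eq:pieces} with $j=i$ to the arc $a$. By \eqref{eq:veer} we get $P(g_i)^{-1}\beta_i(a_i)\geq a$, that is, $\beta_i(a_i)\geq a_i$. Applying it with $j=m+i$ to the arc $a_i$ gives $a_i\geq\beta_{m+i-1}(a_i)$. Since $\beta_i\leq\beta_m\leq\beta_{m+i-1}$, we conclude that
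\[
a_i\leq\beta_i(a_i)\leq\beta(a_i)\leq\beta_{m+i-1}(a_i)\leq a_i .
\]
Hence $P(\beta(g_i))(a)=P(g_i)(a)$. The arc $P(g)(a)$ determines $g$, because the path from the boundary to $p$ inside the disk that it cuts off is the standard path followed by $g^{-1}$. So $\beta$ fixes every $g_i$, and $\beta\in\Map(F)$. \qed

\section{Encoding a group presentation}\label{sec:encode}

Fix $G$ and $S$ as in Theorem~\ref{thm:encode}. The goal of this section is the following.

\begin{prop}\label{prop:encode}
There are a surface $\Sigma$ with one marked point $y$, a subsurface $F$ as in Theorem~\ref{thm:split}, a loop at $y$ for each $s\in S$, and elements $\Phi_1,\Phi_2\in\Map(\Sigma)$ with the following property. A non-empty word $w$ in $S$ is trivial in $G$ if and only if there is $\beta\in\Map(F)$ such that $P(w)\Phi_2\beta$ and $\beta^{-1}\Phi_1$ are both positive.
\end{prop}

\subsection{Rewriting rules and the subsurface $F$}
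Let $X=S\sqcup\{\epsilon\}$, where the letter $\epsilon$ stands for the identity of $G$. Choose a finite presentation of $G$ on $S$ whose relators are non-empty words and include all $ss^{-1}$. Let $\cR$ be the finite set of \emph{rules} consisting of the pairs of words
\[
(x,x),\quad(\epsilon x,x),\quad(x\epsilon,x)\quad(x\in X),\qquad\quad(\text{relator},\epsilon),
\]
and their reverses. These present $G$ as a semigroup. That is, two non-empty words are equal in $G$ exactly when one can pass between them by repeatedly replacing the first word of a rule with the second. Write $r=(u(r),v(r))$ for $r\in\cR$, and extend $u$ and $v$ to words in $\cR$ by concatenation. The next lemma is the usual device behind Post's correspondence problem \cite{Post}.

\begin{lem}\label{lem:post}
If the non-empty word $w$ is trivial in $G$, then there is a non-empty word $\zeta$ in $\cR$ such that $v(\zeta)=u(\zeta)\,w$ as words in $X$.
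\end{lem}

\begin{proof}
Choose a derivation $\epsilon=w_1,w_2,\dots,w_n=w$. Padding with the rules $(x,x)$, we get words $\zeta_j$ with $u(\zeta_j)=w_j$ and $v(\zeta_j)=w_{j+1}$. Let $\zeta=(\epsilon,\epsilon\epsilon)\,\zeta_1\cdots\zeta_{n-1}$. Then $u(\zeta)=\epsilon w_1\cdots w_{n-1}$ and $v(\zeta)=\epsilon w_1\cdots w_n$.
\end{proof}

We describe surfaces as thickenings of ribbon graphs, that is, of graphs with a cyclic order on the half-edges at each vertex. Let $\Gamma$ consist of two roses whose vertices are joined by an edge, the \emph{stem}. The petals are directed. Those of one rose are indexed by $X$ and those of the other by $\cR$. At each of the two vertices the counterclockwise order is the stem, then all outgoing half-edges, then all incoming ones.

Let $F$ be the thickening of $\Gamma$, with marked point $y$ at the midpoint of the stem. A word in $X$ or in $\cR$ determines a loop in $\Gamma$ based at $y$, which we denote by the same symbol.

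\subsection{A rigidity lemma}
Let $a_e$ denote the cocore of the band of a directed edge $e$. It has a \emph{left end} and a \emph{right end}, as seen in the direction of $e$. We say that $\beta(a_e)\geq a_e$ \emph{at an end} if this holds when that end is taken as the starting point. The condition is unaffected by sliding the endpoints of $a_e$ along the boundary.

\begin{lem}\label{lem:forward}
Let $E$ be the thickening, without marked points, of a rose with directed petals whose incoming half-edges are consecutive in the cyclic order. Suppose $\beta\in\Map(E)$ satisfies, for every petal $e$,
\[
\beta(a_e)\geq a_e\ \text{ at the right end},\qquad \beta(a_e)\leq a_e\ \text{ at the left end}.
\]
Then $\beta=1$.
\end{lem}

\begin{proof}
If there are no petals then $E$ is a disk. If $\beta$ fixes some $a_e$, we cut along it and use induction. So suppose that there is at least one petal and that $\beta$ fixes no $a_e$. Put the disjoint arcs $\beta(a_e)$ in minimal position with all the cocores. The hypothesis says that $\beta(a_e)$ leaves both of its endpoints on the forward side of $a_e$.

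Cutting $E$ along the cocores gives a disk. Each $a_e$ gives two sides of this disk: an \emph{entry side}, through which the directed petal enters it, and an \emph{exit side}. The entry sides are consecutive, separated only by intervals of $\partial E$. The arcs $\beta(a_e)$ are cut into disjoint chords, and a chord starts at each endpoint of each entry side.

The first chord of $\beta(a_e)$ begins on an entry side, and the last one ends on an entry side. If a chord ends on an exit side, the next one begins on an entry side. Hence some chord has both ends on entry sides. It cuts off an interval $I$ of the boundary of the disk that contains no exit side. Choose such a chord with $I$ minimal.

No endpoint of an entry side lies in the interior of $I$, since the chord starting there would cut off a smaller interval. So either $I$ lies in a single entry side, or $I$ is the interval of $\partial E$ between two consecutive entry sides. In the first case minimal position forces $I$ to be the whole side, and then $\beta$ fixes that cocore. In the second case the chord is an entire arc $\beta(a_{e'})$ and is parallel to the boundary, although $a_{e'}$ is non-separating. Both cases are impossible.
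\end{proof}

If we forget $y$, collapse the stem and reverse the petals indexed by $X$, then $\Gamma$ becomes a rose of this kind. Note that the lemma fails in the presence of a marked point, which can be pushed along any directed loop. We will use exactly this freedom.

\subsection{Two blocks}
Let $L=X\sqcup\cR$ be the set of petals of $\Gamma$, now regarded as an alphabet. Fix a word $\sigma$ in which each element of $\cR$ occurs exactly once. For a word $z$ in $X$, let $\hat z$ be the word in $L$ obtained by inserting $\sigma$ after every letter. Assign two words in $L$ to each petal by
\[
h_1(x)=h_2(x)=\hat x,\qquad h_1(r)=\widehat{u(r)},\qquad h_2(r)=\widehat{v(r)},
\]
and extend $h_1,h_2$ by concatenation. The purpose of $\sigma$ is that the letter $e$ now occurs in $h_i(e)$ for every petal $e$.

For $i=1$ we call $X$ the \emph{source} rose and $\cR$ the \emph{target} rose. For $i=2$ these roles are exchanged.

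\begin{lem}\label{lem:block}
For $i=1,2$ there is a connected ribbon graph $\Lambda_i\supset\Gamma$, whose additional edges meet $\Gamma$ away from $y$ and from the two vertices, with the following properties. Its thickening $\Sigma_i$ contains disjoint cooriented proper arcs $\alpha_\ell$, $\ell\in L$, and there is a power $\Phi_i$ of a Dehn twist about a curve missing these arcs, such that:
\begin{enumerate}
\item The stem misses the arcs. Each petal $e$ crosses them positively, in the order given by $h_i(e)$.
\item Each $\alpha_e$ starts by crossing the petal $e$, from right to left if $e$ is a source petal and from left to right if $e$ is a target petal. It then leaves $F$ along an edge of $\Lambda_i\setminus\Gamma$.
\item If $z$ and $z'$ are non-empty words in the source and target petals respectively, and $h_i(z)=h_i(z')$, then $P(z')\,\Phi_i\,P(z)^{-1}$ is positive.
\end{enumerate}
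\end{lem}

\begin{proof}
Fix $i$ and write $h=h_i$.

\smallskip
\noindent{\bf Step I} --- {\em Draw the letters on an auxiliary surface.}
Take a square with center $y$. For each $\ell\in L$ attach an untwisted band that leaves the top side and returns to the bottom side. Call the resulting surface $R$, and let $\alpha_\ell$ be the cocore of the band $\ell$.

For each petal $e$ and each occurrence of a letter $\ell$ in $h(e)$ we draw a directed arc in $R$, called a \emph{lane} of $e$. If $e$ is a source petal, the lane starts on the upper half of the right side of the square and follows a straight segment to the top side. It then runs through the band $\ell$, and follows a straight segment from the bottom side to the lower half of the right side. Lanes of target petals are drawn in the same way using the left side.

Within each band the lanes are parallel, and the target lanes lie to the left of the source lanes. Both kinds occur in every band. In the band $e$ we make a lane of $e$ the rightmost one if $e$ is a source petal, and the leftmost one if $e$ is a target petal. We order the endpoints on the vertical sides so that the source lanes are pairwise disjoint, and so are the target lanes. A source lane may cross a target lane in the square, but not if they run through the same band.

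Let $\Lambda^0\subset R$ be the ribbon graph formed by the lanes, the two vertical sides of the square, the horizontal segment through $y$ that joins their midpoints, and the part of each $\alpha_\ell$ between its two outermost lanes. In the thickening of $\Lambda^0$ each $\alpha_\ell$ extends to a proper arc, which we coorient by the direction of the lanes.

\smallskip
\noindent{\bf Step II} --- {\em Complete the lanes to a copy of $\Gamma$.}
We attach new edges to the two vertical sides from the outside. For each pair of consecutive letters of $h(e)$, join the end of the first lane to the start of the second. For each rose add a new vertex. Join it to the midpoint of the corresponding side, to the start of the first lane of each of its petals, and to the end of the last lane of each of its petals. Give it the cyclic order it has in $\Gamma$.

This draws $\Gamma$, with the horizontal segment as part of the stem. The only double points are crossings of a target lane with a source lane. At each crossing add an \emph{overpass}, that is, an edge from the left side of the target lane just before the crossing to its left side just after. Reroute the target petal along the overpass. Now $\Gamma$ is embedded, and (1) and (2) hold.

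\smallskip
\noindent{\bf Step III} --- {\em Pass from $z$ to $z'$ by lassos.}
For loops at $y$, write $z\preceq z'$ if $P(z')\psi P(z)^{-1}$ is positive for some $\psi$ supported away from the arcs $\alpha_\ell$. This relation is transitive. We show that $z\preceq z'$ for $z,z'$ as in (3) by four applications of Lemma~\ref{lem:lasso}. All the twisting curves will miss the $\alpha_\ell$.

For a lane $\kappa$ let $\kappa^\circ$ be the following loop in $\Lambda^0$. It goes horizontally from $y$ to the side on which $\kappa$ starts, up that side to $\kappa$, along $\kappa$, up the same side to its midpoint, and back to $y$. Let $z_1$ be the product of the loops $\kappa^\circ$ over the lanes traversed by $z$, in order. Define $z_2$ in the same way from $z'$. Let $z_3$ be the loop $z'$ as it was drawn before rerouting along the overpasses.

\emph{(a) $z\preceq z_1$.} Represent $z$ by a path without backtracking. Each maximal subpath $\omega$ along the edges added in Step~II is embedded, and it runs from a point of the right side to a higher one. Let $\delta$ be the upward segment of the right side with the same endpoints. Replacing each $\omega$ by $\delta$ turns $z$ into $z_1$. Hence $z_1=\mu_1\cdots\mu_nz$, where each $\mu_j$ is a conjugate of a simple closed curve $\delta\omega^{-1}$ by a path in $\Lambda^0$. The parallel copy on the right of $\delta\omega^{-1}$ runs along the outside of the square and so misses $\Lambda^0$. Thus the $\mu_j$ are lassos whose twisting curves miss $z_1$.

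\emph{(b) $z_1\preceq z_2$.} Since $h(z)=h(z')$, the $j$th lanes $\kappa$ of $z$ and $\kappa'$ of $z'$ run through the same band $\ell$, with $\kappa'$ on the left. The halves of $\kappa^\circ$ and $\kappa'^\circ$ from $y$ to $\alpha_\ell$, together with a segment of $\alpha_\ell$, bound an embedded disk in $R$ lying on the left of $\kappa^\circ$. The same is true of the halves from $\alpha_\ell$ back to $y$. So $\kappa'^\circ=\nu\,\kappa^\circ\,\nu'$, where $\nu$ and $\nu'$ are the clockwise boundaries of these two disks.

The graph $\Lambda^0$ divides each disk into faces, and the clockwise boundary of the disk is a product of conjugates, by paths in $\Lambda^0$, of the clockwise boundaries of its faces. These conjugates are lassos. Their twisting curves are parallel to the boundary of the thickening of $\Lambda^0$, so they miss $\Lambda^0$. Thus $z_2=\mu_1\cdots\mu_nz_1$ for lassos whose twisting curves miss $z_1$.

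\emph{(c) $z_2\preceq z_3$.} The loop $z_3$ is obtained from $z_2$ by replacing upward segments $\delta$ of the left side with embedded paths $\omega$ outside the square. So $z_3=\mu_1\cdots\mu_nz_2$, where each $\mu_j$ is a conjugate of some $\omega\delta^{-1}$ by a path in $\Lambda^0$. When we go down the left side, the outside of the square is on our right. So these are again lassos whose twisting curves miss $\Lambda^0$, and hence miss $z_2$.

\emph{(d) $z_3\preceq z'$.} Here short segments $\delta$ of target lanes are replaced by overpasses $\omega$ attached on their left. The parallel copy on the right of $\omega\delta^{-1}$ follows $\omega$ and the left side of $\delta$. It crosses a source lane, but it misses the loop $z_3$. Conjugating the curves $\omega\delta^{-1}$ by initial segments of $z_3$ gives the required lassos.

\smallskip
\noindent{\bf Step IV} --- {\em Replace $\psi$ by a fixed element.}
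Cut the thickening of our graph along the arcs $\alpha_\ell$. Every boundary component of the cut surface runs along some edge that is not part of an $\alpha_\ell$. So by attaching further edges at interior points of such edges, we can make the cut surface $A$ connected, with connected boundary and genus at least two. Attach two more edges so as to obtain a cut surface $A'\supset A$ with connected boundary and greater genus. Let $\Lambda_i$ be the resulting graph.

By Lemma~\ref{lem:dom}(3) there is $N$ such that $\Phi_i=\Delta_{A'}^N$ satisfies $\Phi_i\geq\psi$ for every $\psi\in\Map(A)$. This includes every $\psi$ found in Step~III, so (3) holds.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:encode}}
Form the ribbon graph $\Lambda_1\cup_\Gamma\Lambda_2$, after sliding along $\Gamma$ so that the additional edges of the two graphs meet it at different points. Add more edges, away from the arcs of Lemma~\ref{lem:block}, until the thickening $\Sigma$ has connected boundary. When $F$ is pushed into the interior of $\Sigma$, every component of its complement meets $\partial\Sigma$. So the complement is connected, as Theorem~\ref{thm:split} requires. The loop assigned to $s\in S$ is its petal.

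Suppose first that $w=1$ in $G$. Take $\zeta$ from Lemma~\ref{lem:post} and put $z=u(\zeta)$. Then $h_1(z)=h_1(\zeta)$ and $h_2(\zeta)=h_2(zw)$. By Lemma~\ref{lem:block}(3), both
\[
P(\zeta)\,\Phi_1\,P(z)^{-1}\qquad\text{and}\qquad P(z)P(w)\,\Phi_2\,P(\zeta)^{-1}
\]
are positive. Put $\beta=P(\zeta)^{-1}P(z)\in\Map(F)$. Conjugating the two elements by $P(z)^{-1}$ shows that $\beta^{-1}\Phi_1$ and $P(w)\Phi_2\beta$ are positive.

Conversely, suppose that $\beta\in\Map(F)$ makes $\beta^{-1}\Phi_1$ and $P(w)\Phi_2\beta$ positive. We use a bar to denote forgetting $y$.

\smallskip
\noindent{\bf Step I} --- {\em We have $\bar\beta=1$.}
Fix $i$ and a petal $e$, and let $\alpha=\alpha_e\subset\Sigma_i$, directed as in Lemma~\ref{lem:block}(2). Choose the cocore $a_e$ to start where $\alpha$ does and to end immediately to the right of the band through which $\alpha$ leaves $F$. We claim that for $g$ supported in $F$,
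\[
g(\alpha)\geq\alpha\quad\text{implies}\quad g(a_e)\geq a_e .
\]
Indeed $\alpha<a_e$, so $g(a_e)>g(\alpha)\geq\alpha$. In the universal cover, an arc strictly between $\alpha$ and $a_e$ must enter that band, or else end on the short boundary interval between the band and $a_e$. The arc $g(a_e)$ does neither, because it lies in $F$ and has the same endpoints as $a_e$. This proves the claim. Arcs in $F$ are ordered in the same way in $F$ and in $\Sigma$, since $F$ is a component of $\Sigma$ cut along arcs.

The map $\Phi_i$ fixes the arcs $\alpha_\ell\subset\Sigma_i$. The elements $\bar\beta^{-1}\bar\Phi_1$ and $\bar\beta\,\bar\Phi_2$ are positive, the second being conjugate to $\bar\Phi_2\bar\beta$. So the claim applies to $g=\bar\beta^{-1}$ when $i=1$, and to $g=\bar\beta$ when $i=2$. We obtain:
\[
\begin{array}{c|cc}
 & \text{left end} & \text{right end}\\ \hline
e\in X & \bar\beta(a_e)\geq a_e\quad(i=2) & \bar\beta(a_e)\leq a_e\quad(i=1)\\
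e\in\cR & \bar\beta(a_e)\leq a_e\quad(i=1) & \bar\beta(a_e)\geq a_e\quad(i=2)
\end{array}
\]
Reversing the petals indexed by $X$ exchanges their left and right ends. The table then becomes the hypothesis of Lemma~\ref{lem:forward}, so $\bar\beta=1$.

\smallskip
\noindent{\bf Step II} --- {\em We have $w=1$ in $G$.}
Recording crossings with the arcs $\alpha_\ell$ defines a homomorphism from $\pi_1(\Sigma_i,y)$ to the free group on $L$. Compose it with the map to $G$ that sends each $x\in X$ to its value and each letter of $\cR$ to $1$. By Lemma~\ref{lem:block}(1), the result sends the petal $x$ to $x$. It sends the petal $r$ to $u(r)$ if $i=1$ and to $v(r)$ if $i=2$. Since $u(r)=v(r)$ in $G$, the two homomorphisms agree on $\pi_1(F,y)$. So they have a common extension $\rho\colon\pi_1(\Sigma,y)\to G$. Call a closed curve \emph{null} if its conjugacy class lies in $\ker\rho$. Every curve in $\Sigma_i$ that misses the $\alpha_\ell$ is null.

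By Step~I, a positive factorization of $\beta^{-1}\Phi_1$ becomes one of $\bar\Phi_1$ when $y$ is forgotten. Now $\bar\Phi_1$ fixes the arcs $\alpha_\ell\subset\Sigma_1$ and the cocores of all edges outside $\Lambda_1$. By Lemma~\ref{lem:cut}, all curves of the factorization are null. The same holds for $P(w)\Phi_2\beta$. Therefore
\[
P(w)=(P(w)\Phi_2\beta)(\beta^{-1}\Phi_1)\,\Phi_1^{-1}\Phi_2^{-1}
\]
is a product of powers of twists about null curves. Such a twist changes any path from $\partial\Sigma$ to $y$ by an element of $\ker\rho$, whereas $P(w)$ changes it by $w^{-1}$. Hence $\rho(w)=1$, that is, $w=1$ in $G$. \qed

\section{Applications}\label{sec:apps}

In this section we prove the remaining results of the introduction. Say that a family of mapping classes $\phi_w$ \emph{encodes} $G$ if it has the form $\phi_w=\psi_{s_1}\cdots\psi_{s_n}\phi$ and $\phi_w$ is positive exactly when $w=1$ in $G$. By Lemma~\ref{lem:cut} this property survives attaching $1$--handles. So we may always make the boundary connected and increase the genus.

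\subsection{Removing the marked point}

\begin{lem}\label{lem:unmarked}
There is a family encoding $G$ on a surface without marked points.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:encode} and Theorem~\ref{thm:split}, the family $P(w)\Phi_2K\Phi_1K^{-1}$ encodes $G$ on a surface with the one marked point $y$. Replace $y$ by a boundary component, and let $c$ be a curve parallel to it. Lifting each $P(s)$ and the element $\Phi_2K\Phi_1K^{-1}$ gives a family $\theta_w$ on the new surface. The kernel of the capping homomorphism is generated by the central element $D_c$, and Dehn twists lift to Dehn twists. So $w=1$ in $G$ if and only if $\theta_wD_c^n$ is positive for some $n\in\Z$.

Attach $1$--handles to get a surface $\Sigma$ with connected boundary and genus at least two. Then $c$ is non-separating, and the last equivalence still holds by Lemma~\ref{lem:cut}. By Lemma~\ref{lem:dom}(2) there is $N$ such that $D_c^{-n}\Delta_\Sigma^N$ is positive for every $n$. Apply Theorem~\ref{thm:split} with $F$ an annular neighborhood of $c$, and let $K'$ be the element it provides. Then $\theta_wK'\Delta_\Sigma^NK'^{-1}$ is positive if and only if $\theta_wD_c^n$ is positive for some $n$. So this family encodes $G$.
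\end{proof}

\subsection{Making the examples Stein fillable}
We use two results of Baker, Etnyre and Van Horn-Morris. The first is that $\Stein(\Sigma)$ is closed under composition \cite[Corollary 1.5]{BEV}. The second is that on the genus two surface with connected boundary, some element of $\Stein(\Sigma)$ is not positive \cite[Theorem 1.1]{BEV}.

Note also that $\Stein(\Sigma)$ is invariant under conjugation. Attaching a $1$--handle to the page and extending the monodromy by the identity preserves Stein fillability, since it amounts to a connected sum with the standard $S^1\times S^2$. Finally, if $\partial\Sigma$ is connected then $\Dehn^+(\Sigma)\subset\Stein(\Sigma)$, as the chain relation makes every twist a product of non-separating ones.

\begin{lem}\label{lem:threshold}
Let $\Sigma$ have connected boundary and genus at least two, and let $c$ be a non-separating curve. There is a positive $B\in\Map(\Sigma)$ such that $D_c^{-1}B$ lies in $\Stein(\Sigma)$ and is not positive.
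\end{lem}

\begin{proof}
By Lemma~\ref{lem:cut}, the example of \cite{BEV} extends to a non-positive $\chi\in\Stein(\Sigma)$. By Lemma~\ref{lem:dom}(1), some $\Delta_\Sigma^N\chi$ is positive. Write $\Delta_\Sigma^N$ as a product of right handed non-separating twists, and multiply $\chi$ by them one at a time. Every element obtained lies in $\Stein(\Sigma)$. Take the first positive one, and conjugate it so that the last twist added is $D_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:encode}]
Take a family $\theta_w$ encoding $G$ on an unmarked surface $A$ with connected boundary and genus at least two. Attach handles to get a surface $\Sigma$ with connected boundary and greater genus. By Lemma~\ref{lem:dom}(3) there is $N$ with $\theta_w^{-1}\leq\Delta_\Sigma^N$ for all $w$. So there are non-separating curves $c_1,\dots,c_k$, independent of $w$, such that
\begin{equation}\label{eq:defect}
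D_{c_1}\cdots D_{c_k}\theta_w\in\Stein(\Sigma)\quad\text{for all }w.
\end{equation}
If $k=0$ we are done. We show how to lower $k$ by one.

Put $c=c_1$ and take $B$ from Lemma~\ref{lem:threshold}. Apply Theorem~\ref{thm:split} with $F$ an annular neighborhood of $c$, and set
\[
\theta_w'=\theta_wKBK^{-1}.
\]
This is positive if and only if $\theta_wD_c^n$ and $D_c^{-n}B$ are both positive for some $n$. The element $D_c^{-n}B$ is positive exactly when $n\leq0$, and in that case $\theta_w\geq\theta_wD_c^n$. So $\theta_w'$ is positive if and only if $\theta_w$ is, and the new family encodes $G$.

Since $K$ commutes with $D_c$,
\[
D_{c_2}\cdots D_{c_k}\theta_w'=\bigl(D_{c_2}\cdots D_{c_k}\theta_wD_{c}\bigr)\cdot K\bigl(D_c^{-1}B\bigr)K^{-1}.
\]
The first factor is conjugate to the element in \eqref{eq:defect}, and the second is conjugate to $D_c^{-1}B$. So the product lies in $\Stein(\Sigma^+)$. After attaching handles to make the boundary connected again, we have \eqref{eq:defect} for $\theta_w'$ with $k-1$ curves.
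\end{proof}

\subsection{Undecidability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:encode} to a finitely presented group with unsolvable word problem, and let $g_0$ be the genus of the resulting surface. Every surface with non-empty boundary and genus at least $g_0$ is obtained from it by attaching $1$--handles, which preserves both conclusions of that theorem. Write the finitely many elements $\psi_s$ and $\phi$ in the given generators once and for all. Then $w\mapsto\phi_w$ is computable, so an algorithm deciding positivity on $\Stein(\Sigma)$ would solve the word problem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:obstruct}]
The word problem in $\Map(\Sigma)$ is solvable, and Dehn twists form finitely many conjugacy classes. So a search through all products of twists halts exactly on the positive elements. Suppose the given algorithm halted on all but finitely many non-positive elements of $\Stein(\Sigma)$. We could then check for these exceptions, run the algorithm alongside the search, and decide positivity on $\Stein(\Sigma)$. This contradicts Theorem~\ref{thm:main}.
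\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pencil}]
Let $\phi_w$ be the family from the proof of Theorem~\ref{thm:main}. Put $h=g_0+1$, and include its surface in a surface $A$ of genus $h$ with connected boundary. By Lemma~\ref{lem:dom}(3) there is $N\geq1$ with $\phi_w\leq\Delta_A^N$ for all $w$. Suppose $\Sigma\supset A$ has genus $g$ with $4g+2\geq N(4h+2)$. Choose a chain $b_1,\dots,b_{2g}$ in $\Sigma$ whose first $2h$ curves fill $A$. The chain relation gives
\[
\Delta_\Sigma=(D_{b_1}\cdots D_{b_{2g}})^{4g+2}\geq(D_{b_1}\cdots D_{b_{2h}})^{N(4h+2)}=\Delta_A^N\geq\phi_w .
\]
So $\Delta_\Sigma\phi_w^{-1}$ is positive, and a search finds a factorization $D_{c_1}\cdots D_{c_k}$ of it. This extends to a positive factorization of $\Delta_\Sigma$ if and only if $\phi_w$ is positive, that is, if and only if $w=1$.
\end{proof}

\end{document}
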